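\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\mfg}{\mathfrak g}
\newcommand{\mfB}{\mathfrak B}
\newcommand{\mfC}{\mathfrak C}
\newcommand{\mfX}{\mathfrak X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\sF}{\mathscr F}
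\newcommand{\sfW}{\mathsf W}
\newcommand{\sfn}{\mathsf n}
\newcommand{\sfr}{\mathsf r}
\newcommand{\sfm}{\mathsf m}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\eps}{\varepsilon}

\title{Space-time localisation and the infinite volume limit\\ for three-dimensional Yang--Mills}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a priori estimates for the stochastic Yang--Mills equation in three dimensions, for every compact semisimple structure group and every coupling. The estimates are local in space and uniform in both the initial condition and the size of the torus. It follows that the invariant measures are tight as the torus grows. Their limit points are translation invariant random gauge fields on $\R^3$ which behave like the free Maxwell field at short distances.

The equation has no damping, and its deterministic part has arbitrarily large stationary solutions. We replace coercivity by a Liouville theorem for \emph{stable} solutions, and show that the noise drives the field away from all the others.
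\end{abstract}

\tableofcontents

\section{Introduction}

Solutions of singular stochastic PDEs with superlinear damping obey local bounds that do not depend on initial or boundary data \cite{MW20,CMW23}. Bounds that are local in space are what allows stochastic quantisation to reach infinite volume, see e.g.\ \cite{GH21}. Chevyrev and Gubinelli \cite{CG25} derive them from a scaling principle: where the field is large, the noise is effectively small, so it suffices that the deterministic equation be coercive. They ask whether scaling methods apply to equations without damping, and name the 3D Yang--Mills equation as a case with only a local solution theory.

The deterministic Yang--Mills flow is far from coercive, since a constant abelian field of any strength is stationary. We show that local bounds nevertheless hold for the stochastic equation. The reason is that a small noise cannot be neglected near an unstable stationary solution, and every non-flat stationary solution on $\R^3$ with bounded curvature is unstable.

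\medskip\noindent\textbf{Setting and main results.}
Let $G$ be a compact connected semisimple Lie group, such as $SU(n)$. Equip its Lie algebra $\mfg$ with any $\Ad$-invariant inner product; this choice contains the coupling constant. On $\T_L=(\R/L\mathbb Z)^3$ consider
\begin{equation}\label{eq:SYM}
\partial_tX=-d_X^*F_X-d_Xd^*X+C^\eps X+\xi^\eps=\Delta X+X\partial X+X^3+C^\eps X+\xi^\eps ,
\end{equation}
where $\xi^\eps$ is a mollified $\mfg^3$-valued space-time white noise and $C^\eps$ is the gauge covariant counterterm. Chandra, Chevyrev, Hairer and Shen \cite{CCHS} showed that, as $\eps\downarrow0$, this defines a Markov process on gauge orbits up to a possible explosion. The field is a distribution. As in \cite{Lus10,CC24,CCHS}, we observe it by running the deterministic Yang--Mills flow for a time $s>0$, and we write $F_s(X)$ for the resulting curvature. Informally, our results are the following.

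\begin{theorem}\label{thm:informal1}
The process does not explode. For all $s\in(0,1]$ and $t>0$, all moments of $|F_s(X_t)(x)|$ are bounded uniformly in the point $x$, the initial condition and the size $L$ of the torus.
\end{theorem}

\begin{theorem}\label{thm:informal2}
The invariant measures on $\T_L$ are tight as $L\to\infty$. Every limit point is a translation invariant measure on gauge fields on $\R^3$, whose short distance scaling limit is the free Maxwell field. The dynamic started from the trivial connection converges as $L\to\infty$, and its limit is Euclidean invariant.
\end{theorem}

The precise statements are Theorems \ref{thm:bound} and \ref{thm:limit}.

\medskip\noindent\textbf{Method of proof.}
There are two steps.

The first step treats tori whose size is polynomial in $1/\lambda$, where $\lambda\ll1$ is the length scale of the largest curvature. After rescaling by $\lambda$, the noise has size $\sqrt\lambda$. We restart the equation at unit time intervals in a gauge where the connection is bounded. Its smooth part then follows the deterministic flow, up to Gaussian jumps of size $\sqrt\lambda$. Because the energy is subcritical in three dimensions, the curvature can stay large only if somewhere the field stays close to a non-flat stationary solution for a long time. That solution is unstable. A Cameron--Martin shift of the noise in the unstable direction grows to order one within a time $O(\log\frac1\lambda)$, so such an event is very unlikely. Hence the curvature decreases.

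The second step removes the restriction on the volume. The first step bounds the field on $\T_L$ by a small power of $L$. This bound gives a speed of propagation so small that, near a given point, the process can be coupled to one on a torus of side about $\sqrt L$. On that torus the first step gives a better bound. Iterating, we remove all dependence on $L$.

Two further remarks are in order.
\begin{itemize}
\item \textbf{Changes of gauge.} Restarts cannot be avoided. On pure gauges the deterministic part of \eqref{eq:SYM} is the harmonic map heat flow, which can blow up in three dimensions.
\item \textbf{Role of the group.} Semisimplicity is used twice: to make constant fields unstable, and to pass to a compact simply connected cover, for which bounded curvature implies a bounded gauge on a torus of any size.
\end{itemize}

\noindent\textbf{Comparison to other results.}
On the two-dimensional torus, global solutions were obtained for pure Yang--Mills in \cite{CS23}, for the Abelian Higgs model in \cite{BC24}, and for non-abelian Yang--Mills--Higgs by Bringmann, Cao, Hairer and Zhao \cite{BCHZ}. The last is the closest earlier work. It also changes gauge along the dynamic, and it also uses that the noise pushes the field away from Yang--Mills connections. In three dimensions the published dynamical theory \cite{CCHS,CS25} is local in time and set on a fixed torus. Balaban \cite{Bal85} proved ultraviolet stability of the lattice theory. Our description of the limit through its flow is that of Cao and Chatterjee \cite{CC24}. Scalar equations without damping are treated in \cite{ES26,SS26}.

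The scaling point of view comes from \cite{CG25}, and the doubling argument from \cite{PQS07}. Our Liouville theorem combines the test variation used in \cite{BL81,Ste10} to show that curvature is parallel with the Nielsen--Olesen instability \cite{NO78}. That noise avoids unstable equilibria is classical in finite dimensions \cite{Pem90}. We also use the monotonicity of Dirichlet quotients \cite{BT73} and a control in the spirit of \cite{HM18}.

\medskip\noindent\textbf{Open problems.}
\begin{itemize}
\item \textbf{Large distances.} We do not prove that the infinite volume limit of the invariant measures is unique, nor that it has a mass gap.
\item \textbf{Axioms.} The measures are defined by stochastic quantisation. We do not identify them with lattice limits and do not prove reflection positivity.
\item \textbf{Tails.} Our exponents are not optimised. We expect a large field at scale $\lambda$ to have probability $e^{-c/\lambda}$.
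\end{itemize}

\subsection{Notation}

Gauge transformations with values in the universal cover of $G$ project to $G$, so we may and do assume that $G$ is simply connected. For a connection $A$, let $\nabla_A=\partial+[A,\cdot]$, let $F=F_A$ be its curvature, $|F|^2=\sum_{i<j}|F_{ij}|^2$, and let $U\cdot A=\Ad_UA-(dU)U^{-1}$. Derivatives $\nabla^jF$ are always covariant. Set $v(A)=-d_A^*F_A$. The \emph{Yang--Mills flow} is $\partial_tB=v(B)$. The \emph{DeTurck flow} $\Phi_t$ is \eqref{eq:SYM} without its last two terms. If $\bar X$ solves the latter and $V^{-1}\partial_tV=-d^*\bar X$, then $V\cdot\bar X$ solves the former.

For a $\mfg$-valued one-form $w$, set $(\sfW_Aw)_i=[F_{ji},w_j]$ and
\[
J_A=d_A^*d_A+\sfW_A,\qquad H_A=J_A+d_Ad_A^*=\nabla_A^*\nabla_A+2\sfW_A,\qquad Q_A(w)=\langle J_Aw,w\rangle_{L^2}.
\]
Thus $Q_A$ is the second variation of the energy. If $w=B'-B$ and $\bar B=\frac12(B+B')$, then $F_{B'}-F_B=d_{\bar B}w$, and therefore
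\begin{equation}\label{eq:midpoint}
v(B')-v(B)=-d_{\bar B}^*d_{\bar B}w-\tfrac12(\sfW_B+\sfW_{B'})w .
\end{equation}
Gauge covariance of $v$ gives $J_Ad_A\omega=[\omega,v(A)]$. Hence, along the Yang--Mills flow,
\begin{equation}\label{eq:intertwine}
(\partial_t+H_B)d_B\omega=d_B(\partial_t+d_B^*d_B)\omega .
\end{equation}

We write $\mfB(x,r)$ for a ball, $\mfC((t,x),r)=[t-r^2,t]\times\mfB(x,r)$ for a backward cylinder, and $P_t$ for the heat semigroup. We write $\bar p_t$ for the heat kernel at time $Ct$, where $C$ may change from line to line. H\"older--Besov norms involve a supremum over the whole domain.

\section{Setup and main results}

\subsection{The Markov process}

Fix $\kappa=2^{-10}$. The state space $\cS$ of \cite{CCHS} is a Polish space of distributional connections, with a size function $\Sigma$. It depends on exponents, which we take close to their limiting values:
\[
\eta\in(-\tfrac12-\kappa,-\tfrac12),\qquad \delta\in(1-\kappa,1),\qquad -\kappa<\beta<-2(1-\delta).
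\]
Every $x\in\cS$ has a finite value of
\[
\Theta(x)=\sup_{0<t\le1}\Big\{t^{-\eta/2}\|P_tx\|_\infty+\big(t^\delta\|P_tx\otimes\nabla P_tx\|_{C^\beta}\big)^{1/2}\Big\}.
\]
We use the following results of \cite{CCHS}.
\begin{itemize}
\item[(P1)] (Thm.~1.7 and Prop.~5.7.) The counterterm is $C^\eps=C^\eps_{\rm BPHZ}+\check C$, with $\check C$ independent of $\eps$. For $x\in\cS$, the solution $X^\eps$ of \eqref{eq:SYM} started from $x$ converges in probability to a continuous $\cS$-valued process $X$, up to the time $T_*$ at which $\Sigma(X)$ blows up.
\item[(P2)] (Sec.~2.) The DeTurck flow is defined for a short time on $\cS$ and depends continuously on the initial condition. One writes $x\sim x'$ if $\Phi_sx$ and $\Phi_sx'$ are gauge equivalent for small $s>0$. Smooth gauge transformations act on $\cS$, and $U\cdot x\sim x$.
\item[(P3)] (Thm.~1.9 and Sec.~7.) There is a Markov process on $\cS/{\sim}$ with a cemetery state. It is the projection of every generative process, that is, of every process which follows $X$ and jumps within its orbit at stopping times until its orbit blows up. In particular its semigroup $\bP^L_t$ satisfies, for $f\ge0$ vanishing on the cemetery,
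\begin{equation}\label{eq:Markov}
\bP^L_tf([x])\ge\E\big[f([X_t]);\,t<T_*\big].
\end{equation}
\item[(P4)] (Secs.~2 and 3.) The solution $\Psi$ of the stochastic heat equation with $\Psi_0=0$ is continuous in $\cS$. For some $\kappa'\in(0,\kappa)$, the size $\Sigma(x+u)$ is bounded in terms of $\Sigma(x)$ and $\|u\|_{C^{-\kappa'}}$.
\end{itemize}
These are stated there for $L=1$, but the side length plays no role in the proofs. The counterterm is built from integrals of the mollifier and of a compactly supported truncation $K$ of the heat kernel, so it is the same for all $L\ge L_0$. Throughout, $L\ge L_0$ is a power of $2$. We take $K$ and the mollifier non-anticipative and radial in space.

For $\varphi$ with bounded derivatives,
\begin{equation}\label{eq:Theta}
\Theta(x+u)\lesssim\Theta(x)+\|u\|_{C^{-1/4}},\qquad\Theta(\varphi x)\lesssim\Theta(x).
\end{equation}
The first bound holds because the new products are $O(t^{(\eta-5/4)/2})$. The second follows from $P_t(\varphi x)=\varphi P_tx+O(t^{(\eta+1)/2})$ and $\nabla P_t(\varphi x)=\varphi\nabla P_tx+O(t^{\eta/2})$, which also show that $\varphi x\in\cS$.

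\subsection{Gauge fields on \texorpdfstring{$\R^3$}{R3}}

Let $\mfX$ be the set of smooth solutions $B$ of the Yang--Mills flow on $(0,1]\times\R^3$, modulo time-independent gauge transformations. Putting $B_1$ in radial gauge identifies $\mfX$ with the quotient by $G$ of a closed subset of $C^\infty$. Thus $\mfX$ is Polish, and the Euclidean group acts on it continuously. By Lemma \ref{lem:Bernstein} below, a subset of $\mfX$ is relatively compact if its curvatures are uniformly bounded on each compact set. The continuous pseudo-metrics
\[
d_\lambda(B,B')=\inf_U\sup_{[\lambda^2,1]\times\mfB(0,1/\lambda)}\big(|B-U\cdot B'|+|F_B-\Ad_UF_{B'}|\big)
\]
separate points, by Arzel\`a--Ascoli. Hence bounded functions which are Lipschitz for some $d_\lambda$ determine probability measures on $\mfX$.

By (P2) and the global existence of the flow in three dimensions \cite{Rad92}, each orbit on $\T_L$ defines a periodic element of $\mfX$, whose curvature at time $s$ we denote by $F_s$. In this way we regard functions on $\mfX$ as functions of orbits.

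\subsection{Main results}

\begin{theorem}\label{thm:bound}
The process on $\T_L$ does not explode. There is $N_0$ such that, for every $p\ge1$, there is $C_p$ with
\[
\E_z\Big[\sup_{s'\in[s,1]}\sup_{\mfB(x,1)}|F_{s'}(X_t)|^p\Big]\le C_p\,(s\wedge t)^{-N_0p}
\]
for all $L$, all initial orbits $z$, all $x\in\T_L$, $s\in(0,1]$ and $t>0$.
\end{theorem}

Let $\mathfrak h$ be the $\mfg^3$-valued Gaussian free field on $\R^3$ with covariance $(-2\Delta)^{-1}$.

\begin{theorem}\label{thm:limit}
\begin{itemize}
\item[(a)] For every $L$ there is a unique invariant probability measure $\mu_L$. The family $(\mu_L)$ is tight on $\mfX$. Every limit point $\mu$ as $L\to\infty$ is translation invariant and satisfies the bound of Theorem \ref{thm:bound} with $t=1$.
\item[(b)] Under any such $\mu$, the field $x\mapsto s^{3/2}|F_s(\sqrt s\,x)|^2$ converges as $s\downarrow0$ to $|dP_1\mathfrak h|^2$ in the sense of finite-dimensional distributions. In particular $\mu$ gives no mass to flat connections.
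\item[(c)] For every dyadic rational $t>0$, the law $\bP^L_t([0],\cdot)$ converges on $\mfX$ as $L\to\infty$. The limit is invariant under all isometries of $\R^3$.
\end{itemize}
\end{theorem}

\section{Deterministic bounds}

\subsection{Estimates on the flow}

\begin{lemma}[Doubling]\label{lem:doubling}
Let $f$ be bounded, $f(z_0)\ge\rho^{-2}$ and $M>0$. Then there are $z$ and $r=2^{-j}\rho$, $j\ge0$, such that $f(z)\ge r^{-2}$ and $f<4r^{-2}$ on $\mfC(z,Mr)\subset\mfC(z_0,2M\rho)$. The same holds with balls in place of cylinders.
\end{lemma}

\begin{proof}
Start from $(z_0,\rho)$. As long as the cylinder contains a point where $f\ge4r^{-2}$, move to that point and halve $r$. This terminates because $f$ is bounded.
\end{proof}

\begin{lemma}\label{lem:Bernstein}
Let $B$ solve the Yang--Mills flow on $\mfC(z,1)$, except for jumps at finitely many times. Suppose that $|F|\le4$, and that the uniform norms of the jumps of $\nabla^jF$ sum to at most $b_j$. Then $|\nabla^jF|\le C_j$ on $\mfC(z,\frac12)$, where $C_j$ depends only on $b_0,\dots,b_j$.
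\end{lemma}

\begin{proof}
This is the usual Bernstein argument, see \cite{Wei04}. Between jumps, $u_j=|\nabla^jF|^2$ satisfies
\[
(\partial_t-\Delta)u_j\le-2u_{j+1}+C\textstyle\sum_{i\le j}(u_iu_{j-i}u_j)^{1/2}.
\]
Suppose $u_0,\dots,u_j$ are bounded on some cylinder. For $A$ large, $f=(A+u_j)u_{j+1}$ satisfies $(\partial_t-\Delta)f\le-cf^2+C$. So for a suitable cut-off $\varphi$, the quantity $\max\varphi f$ cannot increase between jumps while it exceeds a constant. At a jump, $1+\max\varphi f$ is multiplied by at most $e^{Cb}$, where $b$ is the size of the jump of $\nabla^jF$ and $\nabla^{j+1}F$. This bounds $u_{j+1}$ on a slightly smaller cylinder.
\end{proof}

Along the flow on a torus, the case $j=0$ and an integration by parts give, for Lipschitz $\chi$,
\begin{equation}\label{eq:energy}
\frac d{dt}\|F\|_\infty\le C\|F\|_\infty^2,\qquad\int\chi^2\partial_t|F|^2\le-\int\chi^2|v|^2+C\int|\nabla\chi|^2|F|^2 .
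\end{equation}

\begin{lemma}\label{lem:crude}
\begin{itemize}
\item[(a)] If a Yang--Mills flow on $\T_L$ has $\|F_0\|_\infty\le\Lambda$ with $\Lambda\ge1$, then $\|F_s\|_\infty\lesssim\Lambda^4$ for $s\le1$, uniformly in $L$.
\item[(b)] For two flows $B,B'$, possibly with jumps, $\nabla^j_B(B'-B)$ is bounded by a polynomial in the elapsed time and in the bounds on finitely many covariant derivatives of the initial difference, of the two curvatures and of the jumps.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:energy} with $\chi=e^{-|\cdot-x|}$, the energy in every unit ball stays $O(\Lambda^2)$. Suppose $|F|$ first reaches a value $r^{-2}\gg\Lambda$ at $(s,x)$. Then $s\ge r^2$ by \eqref{eq:energy}. Lemma \ref{lem:Bernstein} at scale $r$ shows that $\mfB(x,r)$ carries energy at least $c/r$. Hence $r\gtrsim\Lambda^{-2}$.

(b) Use induction on $j$. With $w=B'-B$, the derivative $\partial_t\nabla_B^jw$ is a polynomial in the covariant derivatives of $v(B)$ and $v(B')$ and in $\nabla_B^iw$ for $i<j$.
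\end{proof}

\subsection{Stable solutions}

\begin{theorem}[Liouville]\label{thm:Liouville}
Let $A$ be a smooth connection on $\R^3$ with bounded curvature and $v(A)=0$. If $Q_A(w)\ge0$ for all compactly supported $w$, then $A$ is flat.
\end{theorem}

\begin{proof}
\emph{Step 1: parallel curvature is unstable.} Suppose $\nabla F=0$ and $F\neq0$. Then the components of $F$ commute. In radial gauge they are constant and $A_j=\frac12x_iF_{ij}$. Since $\mfg$ is semisimple, some root does not vanish on $F$. Identify its root plane with $\mathbb C$. After a rotation of $\R^3$, $F$ acts on this plane as $ib\,dx_1\wedge dx_2$ with $b>0$. There $\nabla_A^*\nabla_A$ is the Landau Hamiltonian, with spectrum $[b,\infty)$, and $\sfW_A$ is a constant matrix with eigenvalue $-b$. So the spectrum of $H_A$ starts at $-b$. As $J_A\le H_A$, the form $Q_A$ takes negative values.

\emph{Step 2: a local lower bound.} We claim that there is $M$ such that every $A$ as in the statement satisfies
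\begin{equation}\label{eq:nonparallel}
|F(x)|\ge\rho^{-2}\quad\Longrightarrow\quad\int_{\mfB(x,2M\rho)}|\nabla F|^2\ge M^{-1}\rho^{-3}.
\end{equation}
By doubling and scaling, it suffices to show $\int_{\mfB(0,M)}|\nabla F|^2\ge1/M$ when $|F(0)|\ge1$ and $|F|\le4$ on $\mfB(0,M)$. If this failed for a sequence $M\to\infty$, then by Lemma \ref{lem:Bernstein} a subsequence would converge smoothly in radial gauge. The limit would be stable with non-zero parallel curvature, contrary to Step 1.

\emph{Step 3: conclusion.} Let $\chi=e^{-|x|/R}$, $\mathcal E=\int\chi^2|F|^2$ and $w=\chi\,{*F}$. This is an admissible test form by approximation. The one-form $*F$ is closed and coclosed for $d_A$, so the Weitzenb\"ock formula gives
\[
\|\nabla_Aw\|^2+\langle\sfW_Aw,w\rangle=\|d_Aw\|^2+\|d_A^*w\|^2=R^{-2}\mathcal E .
\]
Stability gives $-\langle\sfW_Aw,w\rangle\le\|d_Aw\|^2\le R^{-2}\mathcal E$. Hence $\int\chi^2|\nabla F|^2\lesssim R^{-2}\mathcal E$. Integrating \eqref{eq:nonparallel} against $\chi^2(x)\,dx$, we obtain for $\rho\le R$
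\[
\int_{\{|F|\ge\rho^{-2}\}}\chi^2\lesssim\rho^6R^{-2}\mathcal E .
\]
Summing over dyadic $\rho\le\theta R$ gives $\mathcal E\le C\theta^2\mathcal E+C(\theta R)^{-4}R^3$. For small fixed $\theta$ this yields $\mathcal E\lesssim1/R$. Now let $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem:unstable}
Given constants $(C_j)$, there is $M_0$ with the following property. Let $A$ be a connection on $\mfB(0,M_0)$ with $|\nabla^jF|\le C_j$ for all $j$, $|v(A)|\le1/M_0$, and $\sup_{\mfB(0,2)}|F|\ge\frac12$. Then there is $\phi\in C_c^\infty(\mfB(0,M_0))$ with
\[
\|\phi\|_{L^2}=1,\qquad\|\nabla_A\phi\|_{L^2}+\|\nabla_A^2\phi\|_{L^2}\le M_0,\qquad Q_A(\phi)\le-1/M_0 .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $M_0\to\infty$. In radial gauge a subsequence converges smoothly to a non-flat solution of $v(A)=0$ with bounded curvature. Theorem \ref{thm:Liouville} provides a test form for the limit, and the same form works for all late members of the subsequence.
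\end{proof}

\section{One step of the equation}\label{sec:step}

From now on $\lambda$ is small and $L\le\lambda^{-N}$, where $N$ is arbitrary but fixed. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $p$, its probability is at least $1-C\lambda^p$, with $C$ depending only on $p$, $N$ and $\mfg$.

In \emph{rescaled units}, $X$ is replaced by $\lambda X(\lambda^2t,\lambda x)$. The nonlinearity is unchanged and the noise becomes $\sqrt\lambda\,\xi$. We write $\|\cdot\|_\alpha$ for the $C^\alpha$ norm in these units. The function $\Theta$ is always evaluated in the original units, so that $\|y\|_\eta\lesssim\lambda^{1+\eta}\Theta(y)$.

\subsection{First order expansion}

We state the expansion in rescaled units. Let $c_0>0$ be a small universal constant.

\begin{definition}
A state $x=a+y+e\in\cS$ is \emph{$\lambda$-tame} if $a$ is smooth and
\[
\|a\|_\infty\le c_0,\qquad\Theta(y)\le\lambda^{-\kappa},\qquad\|e\|_{-1/4}\le\lambda^{9/20}.
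\]
\end{definition}

The DeTurck flow $\bar X_t=\Phi_ta$ exists on $[0,1]$, and $\|\partial^j\bar X_t\|_\infty\lesssim t^{-j/2}$. Let $\cU(t,s)$ be the propagator of its linearisation. This linear equation has the form $\partial_t-\Delta+b\cdot\partial+c$, with $|\partial^jb|\lesssim t^{-j/2}$ and $|\partial^jc|\lesssim t^{-(j+1)/2}$. For any such operator, Duhamel iteration gives the kernel and smoothing bounds
\begin{equation}\label{eq:kernel}
|\cU(t,s)-P_{t-s}|\lesssim(t-s)^{1/2}\bar p_{t-s},\quad|\partial\cU(t,s)|\lesssim(t-s)^{-1/2}\bar p_{t-s},\quad\|\cU(1,0)u\|_{C^j}\lesssim\|u\|_\eta .
\end{equation}
We also record that, for kernels $\mathcal T$ independent of the noise,
\begin{equation}\label{eq:Gaussian}
|\mathcal T(s)|\lesssim(1-s)^{1/2}\bar p_{1-s}\quad\Longrightarrow\quad\Big\|\sqrt\lambda\int_0^1\mathcal T(s)\xi_s\,ds\Big\|_{-1/4}\le\lambda^{0.48}\quad\text{w.o.p.}
\end{equation}
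Indeed, this Gaussian field has pointwise variance $O(\lambda)$, the volume is polynomial in $1/\lambda$, and $L^q\subset C^{-1/4}$ for large $q$.

\begin{proposition}\label{prop:step}
Let $x$ be $\lambda$-tame. Then w.o.p.\ the solution $X$ started from $x$ exists on $[0,1]$, and
\[
X_1=\bar X_1+\cU(1,0)(y+e)+Z+\sfr,\qquad Z=\sqrt\lambda\int_0^1\cU(1,s)\xi_s\,ds,\qquad\|\sfr\|_{-1/4}\le\lambda^{3/4}.
\]
Moreover $\Phi_1x=\bar X_1+\cU(1,0)(y+e)+O(\lambda^{3/4})$ in $C^1$, and $\|\Phi_sx\|_{C^j}\lesssim1$ for $s\in[\frac12,1]$.
\end{proposition}

In the rest of this section we return to the original units, and set $T=\lambda^2$ and $\sfn=\lambda^{-2\kappa}$. Let $\Psi^\eps$ solve the stochastic heat equation with noise $\xi^\eps$ and zero initial condition. Define
\[
Y=P_ty+\Psi^\eps,\quad\zeta=\mathbf 1_{0<t<1}Y\otimes\nabla Y,\quad\Psi^{(1)}=K*\xi^\eps,\quad\Psi^{(2)}=K*(\Psi^{(1)}\otimes\nabla\Psi^{(1)}).
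\]

\begin{lemma}\label{lem:stochastic}
Uniformly in $\eps$, the following holds w.o.p. The BPHZ model of $\xi^\eps/\sfn$ is bounded by a constant on every unit cube of $[-1,2]\times\T_L$, and
\[
\|\Psi^{(1)}_0\|_{C^\eta}\le\sfn,\qquad\sup_{t\le1}\|\Psi^{(2)}_t\|_{C^{-\kappa'}}+\|\zeta\|_{C^{-2-2\kappa}}\le\sfn^2 ,
\]
where the last norm is parabolic. Also $\Theta(\Psi_T)\le\lambda^{-\kappa/2}$ w.o.p.
\end{lemma}

\begin{proof}
There are polynomially many unit cubes, so it suffices to bound all moments on one cube. For the model this is \cite{CH16}. The other fields lie in Wiener chaoses of order at most two, so second moments and Kolmogorov's criterion suffice.

In the parabolic distance, the covariances of $\Psi^\eps$ and $\Psi^{(1)}$, with $j\le2$ derivatives in total, are $O(|z-z'|^{-1-j})$. The products with their own gradients are centred, by reflection symmetry, and have covariance $O(|z-z'|^{-4})$. Thus $\Psi^{(2)}$ has logarithmic covariance.

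Test $\zeta$ at scale $\varrho$. The part quadratic in $\Psi^\eps$ is of size $\varrho^{-2}$. The mixed parts are of size $\Theta(y)\varrho^{\eta-3/2}$, since $|\partial^jP_ty|\lesssim\Theta(y)t^{(\eta-j)/2}$. The part quadratic in $y$ is at most $C\Theta(y)^2\varrho^{\beta-2\delta}$. All three exponents exceed $-2-\kappa$.

Finally, $P_s\Psi_T\otimes\nabla P_s\Psi_T$ tested at scale $\varrho$ has variance at most $C\min(s^{-2},\varrho^{-3}s^{-1/2})\le C\varrho^{2\beta'}s^{-2-\beta'}$. Its $s$-derivative obeys the same bound multiplied by $s^{-2}$. Take $\beta<\beta'<-2(1-\delta)$.
\end{proof}

We call the first event in Lemma \ref{lem:stochastic} the \emph{good event}.

\begin{proof}[Proof of Proposition \ref{prop:step}]
Work on the good event with the model of $\xi^\eps/\sfn$, where the noise symbol has degree $-\frac52-\kappa$. We use the spaces $\mathscr D^{\gamma,\theta}$ of \cite[Sec.~6]{Hai14} on $(0,T]\times\T_L$, with $\gamma=\frac32+2\kappa$ and norms taken uniformly over unit cubes. Let $\cG$ denote the lift of convolution with the heat kernel over positive times, and $\cP$ the lift of the heat semigroup. All estimates below are local up to the Gaussian tail of $P-K$, and so are uniform in $L$.

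\emph{Step 1: multilinear bounds.} Let $\cY$ be the lift of $Y/\sfn$. It is bounded in $\mathscr D^{\gamma,-1/2-\kappa}$. We seek the remainder $\cV$ in $\mathscr D^{\gamma,-1/4}$, with values in the sector of regularity $-2\kappa$. For $\cW$ in either of these two spaces, with weight $\theta$, put $\|\cW\|_\lambda=\lambda^{1+\theta}\|\cW\|_{\gamma,\theta}$.

Each weight is at most the regularity of its sector. So weights add under multiplication, and a derivative lowers the weight by one \cite[Props.~6.12, 6.15]{Hai14}. By \cite[Thm.~7.1, Lem.~7.3]{Hai14}, $\cG$ maps weight $\theta\in(-2,-\frac14]$ to weight $-\frac14$ with norm $O(\lambda^{\theta+9/4})$. Therefore
\begin{equation}\label{eq:multilinear}
\|\cG(\cW_1\partial\cW_2)\|_\lambda\lesssim\|\cW_1\|_\lambda\|\cW_2\|_\lambda,\quad\|\cG(\cW_1\cW_2\cW_3)\|_\lambda\lesssim\prod_i\|\cW_i\|_\lambda,\quad\|\cG\cW\|_\lambda\lesssim\lambda^2\|\cW\|_\lambda .
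\end{equation}
The only exception is $\cY\partial\cY$, which has weight $-2-2\kappa$. It carries no renormalisation, and $\zeta/\sfn^2$ extends its reconstruction across $t=0$. By \cite[Lem.~4.12]{GH19}, integration with this prescribed extension gives $\mathcal Q$, bounded in $\mathscr D^{\gamma,-2\kappa}$. Thus $\|\mathcal Q\|_\lambda\lesssim\lambda^{1-2\kappa}$, measured with weight $-\frac14$. Finally $\|\cP u\|_\lambda\lesssim\|u\|_{-1/4}$.

\emph{Step 2: varying the amplitude.} For $0\le\sigma\le\lambda^{-2/5}$, set $\cX=\sigma\sfn\cY+\cV$ and solve
\begin{equation}\label{eq:fixed}
\cV=\cP(a+\sigma e)+\sigma^2\sfn^2\mathcal Q+\cG\big(\cX\partial\cX-\sigma^2\sfn^2\cY\partial\cY+\cX^3+\sigma^2\check C\cX\big).
\end{equation}
The quantities $\sigma\sfn\|\cY\|_\lambda$, $\sigma\|e\|_{-1/4}$, $\sigma^2\sfn^2\|\mathcal Q\|_\lambda$ and $\sigma^2\lambda^2$ are all $o(1)$. So if $\|a\|_{-1/4}$ is below a universal constant, \eqref{eq:fixed} is a contraction with constant $\frac14$ on a ball of fixed radius for $\|\cdot\|_\lambda$. We take $c_0$ much smaller than these constants. The map is polynomial in $\cV$ and $\sigma\lambda^{2/5}$, with bounded coefficients. Hence $\|\partial_\sigma^2\cV\|_\lambda\lesssim\lambda^{4/5}$.

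By \cite{BCCH21} and (P1), the reconstruction of $\cX$ solves \eqref{eq:SYM} with noise $\sigma\xi^\eps$ and initial condition $a+\sigma(y+e)$. Its counterterm is a polynomial in $\sigma$ which is divisible by $\sigma^2$ and equals $C^\eps$ at $\sigma=1$. So the reconstruction is $X^\eps$ at $\sigma=1$ and $\bar X$ at $\sigma=0$, and its derivative at $\sigma=0$ solves the linearised equation.

The only symbol of negative degree in $\cV$ is the one representing $\Psi^{(2)}$. It contributes $O(\lambda^{1-\kappa'}\sfn^2)$ to the norm $\|\cdot\|_{-1/4}$ at time $T$. The rest of the reconstruction is the coefficient of $\mathbf 1$. Taylor's formula in $\sigma$ now gives the expansion for $X^\eps$, with error $O(\lambda^{4/5})$. We also obtain
\begin{equation}\label{eq:lifetime}
\sup_{t\le T}t^{1/8}\|X^\eps_t-P_ty-\Psi^\eps_t\|_{C^{-\kappa'}}\le C_\lambda .
\end{equation}

\emph{Step 3: removing the mollifier.} Take an almost surely convergent subsequence. W.o.p.\ the good event occurs infinitely often along it. Then \eqref{eq:lifetime} holds for $X$ up to time $T\wedge T_*$, so $T_*>T$ by (P4), and the expansion passes to the limit.

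For $\Phi$, repeat the argument without noise and counterterm. Then $\cV$ is a classical jet, so its norm controls the gradient. Higher derivatives follow from parabolic smoothing.
\end{proof}

\subsection{Differences of solutions}

At $\sigma=1$, the difference of the nonlinearities of two solutions $\cX,\cX'$ can be written as $\mathfrak L(\cX,\cX')\cD$, where $\cD=\cX'-\cX$. This expression is linear in $\cD$. By \eqref{eq:multilinear}, $\cG\mathfrak L$ has norm at most $\frac14$ on $\mathscr D^{\gamma,-1/4}$.

\begin{lemma}[Locality]\label{lem:locality}
Let $x,x'$ be $\lambda$-tame on two tori, which we identify isometrically on a ball $\mfB(0,\rho)$. Suppose that the noises agree on this ball, and that $|x-x'|\le\epsilon\le1$ there. Let $m=\lambda^{-10}$. Then w.o.p.
\[
|X_T-X'_T|\le C\epsilon+2^{-m/2}\quad\text{on }\mfB(0,\rho-2m^2).
\]
The same bound holds for $\Phi_Tx-\Phi_Tx'$.
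\end{lemma}

\begin{proof}
Work on both good events. The models agree on $\mfB(0,\rho-C)$, so $\cD$ is defined there, and it contains no symbol of negative degree. On the ball, $Y'-Y$ solves the heat equation. Its initial condition $(x'-x)-(a'-a)-(e'-e)$ lies in $C^{-1/4}$ there. Hence $\cD\in\mathscr D^{\gamma,-1/4}$ locally. Let $\mathcal N(\rho')$ be its norm $\|\cdot\|_\lambda$ on $\mfB(0,\rho')$. Then $\mathcal N(\rho-m)\le\lambda^{-C}$.

Subtract the two fixed point equations. The difference of the two terms $\cY\partial\cY$ has weight larger than $-2$, and the difference of the two distributions $\zeta$ is its canonical reconstruction. So inside the ball the right-hand sides differ by $\mathfrak L\cD$. The kernel $K$ has finite range. Points at distance greater than $m$ act only through the Gaussian tail of the heat kernel, on distributions of norm at most $\lambda^{-C}$. Therefore, for $\rho'\le\rho-m$,
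\[
\mathcal N(\rho'-m)\le C\lambda\epsilon+\tfrac12\mathcal N(\rho')+\lambda^{-C}e^{-m}.
\]
Iterate $m$ times, and note that $|X_T^\eps-X_T^{\prime\,\eps}|\lesssim\lambda^{-1}\mathcal N$. Then let $\eps\downarrow0$ as before. The proof for $\Phi$ is the same.
\end{proof}

\begin{lemma}[Overlap]\label{lem:overlap}
Fix $L$ and a sufficiently small $\lambda$. There is $c>0$ such that
\[
\bP^L_{2T}([x],A)-\bP^L_{2T}([x'],A)\le1-c
\]
for all $\lambda$-tame $x,x'$ and all measurable $A$.
\end{lemma}

\begin{proof}
Run both solutions for time $T$ with the same noise. By Proposition \ref{prop:step}, \eqref{eq:Gaussian} and Lemma \ref{lem:stochastic}, w.o.p.\ they reach $y+a$ and $y+a'$, where $y=\Psi_T$ and $\|a\|_{-1/4}+\|a'\|_{-1/4}\lesssim c_0$. It suffices to prove the bound at time $T$ for such a pair. The fixed point problem \eqref{eq:fixed} applies to it.

Let $\theta(t)$ be a smooth cut-off at scale $T$, equal to $1$ for $t\le T/3$ and to $0$ for $t\ge2T/3$. On the good event, \eqref{eq:multilinear} lets us solve
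\[
\cD=\cP(a'-a)+\cG\,\mathfrak L(\cX,\cX+\theta\cD)\cD .
\]
Let $D$ be the reconstruction of $\cD$ and $u^\eps=\dot\theta D$. Then $u^\eps$ is bounded in $C^{1/4}$ by a constant $C_\lambda$. Moreover
\[
\theta\cD=\cP(a'-a)+\cG(\theta\mathfrak L\cD+u^\eps\mathbf 1).
\]
Indeed, the two sides have the same reconstruction, and they have the same non-polynomial part because $\gamma<2$. So $\cX+\theta\cD$ is the solution started from $y+a'$ with additional drift $u^\eps$, and it equals $\cX$ at time $T$. Mollifying $u^\eps$ changes it by $o(1)$ in $C^{\kappa}$. Hence the solution started from $y+a'$ and driven by the mollification of $\xi+u^\eps$ satisfies \eqref{eq:lifetime}, with a larger constant, and is $o(1)$-close to $X^\eps_T$ at time $T$.

The function $D$ solves a classical PDE driven by $\xi^\eps$, so $u^\eps$ is adapted. Off the good event, we switch $u^\eps$ off when its uniform norm exceeds $C_\lambda$. Girsanov's theorem and Cauchy--Schwarz give $\Prob(\xi+u^\eps\in\Gamma)\le C'_\lambda\Prob(\xi\in\Gamma)^{1/2}$ for all $\Gamma$.

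Let $A\subset\cS$ be compact. Take $\Gamma$ to be the set of noises for which the solution from $y+a'$ satisfies \eqref{eq:lifetime} and ends $\epsilon$-close to $A$ in $C^{-1}$. Send $\eps\downarrow0$ and then $\epsilon\downarrow0$. Since \eqref{eq:lifetime} excludes blow-up,
\[
\Prob(X_T\in A,\,T<T_*)\le\tfrac14+C'_\lambda\Prob(X'_T\in A,\,T<T'_*)^{1/2}.
\]
By inner regularity this holds for all Borel $A$. As $\Prob(T_*\le T)\le\frac14$, we conclude with \eqref{eq:Markov}.
\end{proof}

\section{Coercivity in probability}\label{sec:coercive}

In this section $\lambda$ is a power of $2$, and we use rescaled units. Set
\[
\ell=\log(1/\lambda),\qquad R_1=\ell^{400},\qquad R_2=R_1^{50}.
\]
We write $A\preceq A'$ if $A\le\ell^CA'$ for some constant $C$. Let $r_0$ be a large power of $2$, independent of $\lambda$. It will be required to exceed several constants, none of which depends on it. A $\lambda$-tame state is called \emph{$\lambda$-admissible} if in addition $\|F_a\|_\infty\le R_1^{-4}$.

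\subsection{The restart scheme}

We first separate the gauge directions in the linearised equation. Let $\bar X$ be as in Section \ref{sec:step}, and let $B=V\cdot\bar X$ be the corresponding Yang--Mills flow. If $u$ solves the linearised DeTurck equation with source $f$, then
\[
(\partial_t+H_B)\Ad_Vu=\Ad_Vf-d_B\Ad_V[\bar X_j,u_j].
\]
By \eqref{eq:intertwine}, any splitting $u=u^c+d_{\bar X}\omega$ at time $0$ therefore persists if we solve
\begin{equation}\label{eq:split}
(\partial_t+H_B)\Ad_Vu^c=\Ad_Vf,\qquad(\partial_t+d_B^*d_B)\Ad_V\omega=-\Ad_V[\bar X_j,u_j].
\end{equation}
As equations for $u^c$ and $\omega$, both are of the type covered by \eqref{eq:kernel}. Taking $f=\sqrt\lambda\,\xi$ and zero initial data, we obtain $Z=Z^c+d_{\bar X_1}\vartheta$. The bound \eqref{eq:Gaussian} applies to $\vartheta$, and to the differences between $Z$, $Z^c$ and $\sqrt\lambda\int_0^1P_{1-s}\xi_s\,ds$.

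Let $\xi_0,\xi_1,\dots$ be independent white noises, one for each step. Let $\sF_n$ be generated by $\xi_0,\dots,\xi_{n-1}$, together with auxiliary independent randomness for those steps if we wish. A \emph{scheme} starts from an admissible $x_0$. Given a tame $x_n=a_n+y_n+e_n$, define $\bar X_n,\cU_n,Z_n,Z_n^c,\vartheta_n,\sfr_n$ as above, using the noise $\xi_n$. Put
\[
k_n=\cU_n(1,0)(y_n+e_n),\qquad\tilde a_{n+1}=\bar X_n(1)+k_n .
\]
Both are $\sF_n$-measurable, and $\|k_n\|_{C^j}\lesssim\lambda^{2/5}$. The step has two parts.
\begin{itemize}
\item[(i)] If $\|F_{\tilde a_{n+1}}\|_\infty>r_0^{-2}$, stop. Otherwise choose, in any $\sF_n$-measurable way, a smooth $U=U_{n+1}$ such that $a_{n+1}=U\cdot\tilde a_{n+1}$ satisfies $\|a_{n+1}\|_\infty\le c_0/2$. This is possible by Lemma \ref{lem:gauge} at scale $r_0$. Necessarily $|dU|\lesssim1$.
\item[(ii)] Solve the equation from $x_n$, and set $x_{n+1}=U\cdot X_1=a_{n+1}+y_{n+1}+e_{n+1}$, where
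\[
y_{n+1}=\sqrt\lambda\int_0^1P_{1-s}\Ad_U\xi_n(s)\,ds,\qquad e_{n+1}=\Ad_U(Z_n+\sfr_n)-y_{n+1}.
\]
Stop unless the conclusion of Proposition \ref{prop:step} holds, $\Theta(y_{n+1})\le\lambda^{-\kappa/2}$, and
\[
\|e_{n+1}\|_{-1/4}+\|\vartheta_n\|_{-1/4}+\|Z_n\|_\eta+\|Z_n^c\|_\eta\le\lambda^{0.47}.
\]
\end{itemize}
Given $\sF_n$, the noise $\Ad_U\xi_n$ is white, and the commutator of $P_{1-s}$ with $\Ad_U$ is covered by \eqref{eq:Gaussian}. So w.o.p.\ the scheme does not stop in (ii). We say that it is \emph{alive} at $n$ if it reaches $x_n$ without stopping. By \eqref{eq:Markov} and the Markov property,
\begin{equation}\label{eq:scheme}
\bP^L_{n\lambda^2}f([x_0])\ge\E\big[f([x_n]);\,\text{alive at }n\big].
\end{equation}

We now join the flows $\bar X_n$ into one path. Let $\omega_0=0$. For $n\ge0$, apply \eqref{eq:split} to $u=\cU_{n+1}(\cdot,0)(y_{n+1}+e_{n+1})$ with $\omega(0)=\Ad_{U_{n+1}}\vartheta_n$, and let $\omega_{n+1}=\omega(1)$. Then $\|\omega_n\|_{C^j}\lesssim\lambda^{2/5}$. Define
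\[
V_0(0)=1,\qquad V_n^{-1}\partial_tV_n=-d^*\bar X_n,\qquad V_{n+1}(0)=V_n(1)e^{\omega_n}U_{n+1}^{-1},
\]
and, for $t\in[0,1)$,
\[
B_{n+t}=V_n(t)\cdot\bar X_n(t),\qquad\tilde\xi_{n+t}=\Ad_{V_n(t)}\xi_n(t).
\]
The path $B$ solves the Yang--Mills flow and has jumps $\Delta B_n$ at the integers. Its restriction to $[0,n+2)$ is $\sF_n$-measurable. Since $V_n$ is $\sF_n$-measurable, $\tilde\xi$ is a white noise. Together with the auxiliary randomness it generates the same filtration.

Let $\cH(t,s)$ be the propagator of $\partial_t+H_{B_t}$. Applying \eqref{eq:kernel} in each step gives, for $0<t-s\le2$,
\begin{equation}\label{eq:Hkernel}
|\cH(t,s)|\lesssim\bar p_{t-s},\qquad|\nabla_B\cH(t,s)|\lesssim(t-s\vee\lfloor t\rfloor)^{-1/2}\bar p_{t-s}.
\end{equation}
At integer $t$, the second bound is used for the limit from the left.

\begin{lemma}\label{lem:jumps}
While the scheme is alive, $\Delta B_n=O(\lambda^{2/5})$ and
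\[
\Delta B_{n+2}=I_n+O(\lambda^{3/4}),\qquad I_n=\sqrt\lambda\int_n^{n+1}\cH(n+2,s)\tilde\xi_s\,ds .
\]
Both bounds hold in the uniform norm, with any number of covariant derivatives.
\end{lemma}

\begin{proof}
Expanding $e^{\omega_n}\cdot\tilde a_{n+1}$ gives
\[
\Delta B_{n+1}=\Ad_{V_n(1)}\big(k_n-d_{\bar X_n(1)}\omega_n+O(\lambda^{4/5})\big).
\]
This proves the first claim. It also shows that $\Delta B_{n+2}=\Ad_{V_{n+1}(1)}u^c(1)+O(\lambda^{4/5})$, where $u^c$ comes from the splitting that defines $\omega_{n+1}$. With $U=U_{n+1}$,
\[
u^c(0)=\Ad_U\big(Z_n^c+\sfr_n-[k_n,\vartheta_n]\big)=\Ad_{Ue^{-\omega_n}}Z_n^c+O(\lambda^{3/4})\quad\text{in }C^\eta .
\]
By \eqref{eq:split}, $\Ad_{V_{n+1}(0)}$ maps the main term to $\Ad_{V_n(1)}Z_n^c=\sqrt\lambda\int_n^{n+1}\cH(n+1,s)\tilde\xi_s\,ds$. Propagate for one unit of time and use the last bound in \eqref{eq:kernel}.
\end{proof}

By (i) and \eqref{eq:energy}, $|F_B|\le2r_0^{-2}$. The jumps of $\nabla^jF_B$ are $O(\lambda^{2/5})$. So Lemma \ref{lem:Bernstein} applies to $B$ at every scale $r\in[1,R_2]$, with universal constants $C_j$. In particular $\nabla^jF_B$ is bounded for $t\ge1$. Let $M_0$ be given by Lemma \ref{lem:unstable} for these constants.

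\subsection{Escape from stationary solutions}

\begin{definition}
The path $B$ \emph{hovers} at $(x,r)$ at time $t$ if $\sup_{\mfB(x,2r)}|F_{B_t}|\ge\frac12r^{-2}$ and, on $\mfB(x,\ell^3r)$,
\[
|\nabla^jF_{B_t}|\le C_jr^{-2-j}\ \text{ for all }j\ge0,\qquad r^3|v(B_t)|+r^4|\nabla_Bv(B_t)|\le\ell^{-2}.
\]
\end{definition}

\begin{proposition}\label{prop:escape}
Let $r\in[r_0,R_2]$, $n\ge1$ and $T_r=\lceil5M_0\ell r^2\rceil$. Let $\mathcal A$ be the event that the scheme is alive at $n+T_r$ and $B$ hovers at $(x,r)$ throughout $[n,n+T_r]$. Then $\Prob(\mathcal A\mid\sF_n)\le\frac45$.
\end{proposition}

\begin{proof}
Condition on $\sF_n$. We may assume that $B$ hovers at time $n$. Lemma \ref{lem:unstable} at scale $r$ gives a measurable choice of $\phi$, supported in $\mfB(x,M_0r)$, with
\[
\|\phi\|_{L^2}=1,\qquad\|\nabla_{B_n}^j\phi\|_{L^2}\lesssim r^{-j}\ \ (j=1,2),\qquad Q_{B_n}(\phi)\le-(M_0r^2)^{-1}.
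\]
The scheme is a measurable function of $\tilde\xi$ and the auxiliary randomness. Let $B'$ and $\mathcal A'$ be obtained by replacing $\tilde\xi$ with $\tilde\xi+\mathbf 1_{[n,n+1]}\phi$. By Cameron--Martin, $\Prob(\mathcal A)^2\le e\,\Prob(\mathcal A')$. It suffices to show that $\Prob(\mathcal A\cap\mathcal A')=o(1)$, for then $p=\Prob(\mathcal A)$ satisfies $p+p^2/e\le1+o(1)$.

Let $w=B'-B$, which vanishes before time $n+2$. Lemma \ref{lem:crude}(b) gives $|\nabla_B^jw|\preceq1$ everywhere, as long as both paths are defined. Let
\[
\chi=\exp\big(-\operatorname{dist}(\cdot,\mfB(x,M_0r))/(\ell r)\big),
\]
and let $\|\cdot\|_\chi$ be the norm of $L^2(\chi^2)$. Then $\int\chi\preceq1$, and $\chi\le e^{-\ell^2/2}$ outside $\mfB(x,\ell^3r)$. With $\bar B=\frac12(B+B')$ and $\sfW=\frac12(\sfW_B+\sfW_{B'})$, set
\[
\sfm=\|w\|_\chi^2,\qquad\Lambda=-\sfm^{-1}\int\chi^2\big(|d_{\bar B}w|^2+\langle\sfW w,w\rangle\big).
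\]
Note that $\sfm\preceq1$. We show that on $\mathcal A\cap\mathcal A'$, outside an event of small probability, $\sfm$ grows beyond this bound.

\emph{Step 1: the first jump.} By Lemma \ref{lem:jumps},
\[
w_{n+2}=\sqrt\lambda\int_n^{n+1}\cH(n+2,s)\phi\,ds+O(\lambda^{3/4}).
\]
Hovering gives $\|H_{B_t}\phi\|_{L^2}\lesssim r^{-2}$ for $t\in[n,n+2]$. Since
\[
\cH(n+2,s)\phi-\phi=-\int_s^{n+2}\cH(n+2,t)H_{B_t}\phi\,dt,
\]
the bounds \eqref{eq:Hkernel} show that $\lambda^{-1/2}w_{n+2}-\phi$ and its covariant gradient are $O(r^{-2})$ in $\|\cdot\|_\chi$. This changes the quadratic form by $O(r^{-3})$. So for $r_0$ large,
\begin{equation}\label{eq:initial}
\sfm(n+2)\ge\lambda/2,\qquad\Lambda(n+2)\ge\tfrac34(M_0r^2)^{-1}.
\end{equation}

\emph{Step 2: later jumps.} Let $j>n$. Then $I_j$ and $I_j'$ integrate the same noise against $\sF_j$-measurable kernels. With $W=|w|+|w|^2+|\nabla_Bw|$ we have $|(H_{B'}-H_B)f|\lesssim W(|f|+|\nabla_Bf|)$. Interpolation on unit balls with the bounds $|\nabla^i_Bw|\preceq1$ gives $\sup\chi^{1/2}W\preceq\|w\|_\chi^{1/2}$.

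Put $S_j=\sup_{[j,j+2)}\|w\|_\chi$. By Duhamel's formula and \eqref{eq:Hkernel}, for $s\in[j,j+1]$,
\[
\chi^{1/2}\,|\cH'(j+2,s)-\cH(j+2,s)|\preceq S_j^{1/2}\,\bar p_1,
\]
where $\chi$ is evaluated at the output variable. Hence $\E[\|I_j'-I_j\|_\chi^2\mid\sF_j]\preceq\lambda S_j$. As $T_r\preceq1$, Markov's inequality and Lemma \ref{lem:jumps} show that, outside an event of probability $o(1)$, all the later jumps satisfy
\[
\|\Delta w_{j+2}\|_\chi\preceq\lambda^{1/2}S_j^{1/2}+\lambda^{3/4}.
\]

Suppose that just before the jump $\sfm\ge\lambda/4$ and $S_j^2\le2\sfm$. Then $\|\Delta w\|_\chi\preceq\lambda^{1/4}\sqrt\sfm$. Interpolating with $\|\nabla_B^2\Delta w\|_\chi\preceq\lambda^{2/5}$ gives
\[
\|\nabla_B\Delta w\|_\chi\preceq\lambda^{1/8+1/5}\sfm^{1/4}\preceq\lambda^{3/40}\sqrt\sfm .
\]
The coefficients $\bar B$ and $\sfW$ jump by $\preceq\lambda^{2/5}$. So if $\Lambda\ge0$, the jump changes $\Lambda$ and $\log\sfm$ by at most $\lambda^{1/20}$.

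\emph{Step 3: between jumps.} Suppose that $\Lambda\ge0$ and $\sfm\ge\lambda/4$. The region outside $\mfB(x,\ell^3r)$ contributes $O(\lambda^{10})$ to each integral below. Inside it, $|\sfW|\lesssim r^{-2}$, so $\|d_{\bar B}w\|_\chi^2\lesssim r^{-2}\sfm$.

The operator $J=\chi^{-2}d_{\bar B}^*\chi^2d_{\bar B}+\sfW$ is symmetric in $L^2(\chi^2)$. By \eqref{eq:midpoint}, $\partial_tw=-Jw+f$, where $|f|\lesssim(\ell r)^{-1}|d_{\bar B}w|$. Thus $\|f\|_\chi^2\lesssim\ell^{-2}r^{-4}\sfm$. Both paths hover, so $|\partial_t\bar B|\lesssim\ell^{-2}r^{-3}$ and $|\partial_t\sfW|\lesssim\ell^{-2}r^{-4}$ on the ball. The form $h=(J+\Lambda)w$ is orthogonal to $w$, and therefore
\[
\sfm\,\dot\Lambda=2\|h\|_\chi^2-2\langle h,f\rangle_\chi+O(\ell^{-2}r^{-4}\sfm)\ge-C\ell^{-2}r^{-4}\sfm,\qquad\dot\sfm\ge(2\Lambda-C\ell^{-1}r^{-2})\sfm .
\]

\emph{Step 4: conclusion.} Over a time $T_r$, Steps 2 and 3 lower $\Lambda$ by at most $O(\ell^{-1}r^{-2})$, and the jumps change $\log\sfm$ by $o(1)$ in total. Starting from \eqref{eq:initial}, induction shows that the assumptions of both steps persist. It also shows that $\Lambda\ge(2M_0r^2)^{-1}$, and that $\dot\sfm\ge(2M_0r^2)^{-1}\sfm$ between jumps. Hence $\sfm(n+T_r)\gtrsim\lambda e^{2\ell}=\lambda^{-1}$, which contradicts $\sfm\preceq1$.
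\end{proof}

A time interval of length $\ell^6r^2$ contains at least $\ell^4$ consecutive integer intervals of length $T_r$. By a union bound, the following therefore holds w.o.p.
\begin{itemize}
\item[(NH)] Between times $1$ and $\lambda^{-3}$, while the scheme is alive, $B$ does not hover throughout a time interval of length $\ell^6r^2$ at any $(x,r)$ with $x$ an integer point and $r\in[r_0,R_2]$ dyadic.
\end{itemize}

\subsection{Decay of the curvature}

\begin{lemma}\label{lem:decay}
Assume (NH). Let $R\in\{R_1,R_2\}$ and $R^3+1\le t_1\le\lambda^{-3}$, and suppose the scheme is alive at $\lfloor t_1\rfloor$. Then $\|F_{B_{t_1}}\|_\infty\lesssim R^{-1/10}$.
\end{lemma}

\begin{proof}
We first claim that, for dyadic $\rho\le R$ and cylinders contained in the time interval $[1,t_1]$,
\begin{equation}\label{eq:dissipation}
|F(z_0)|\ge\rho^{-2}\quad\Longrightarrow\quad\iint_{\mfC(z_0,8\ell^3\rho)}|v|^2\ge\ell^{-60}\rho^{-1}.
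\end{equation}
Lemma \ref{lem:doubling} gives $z=(t,x)$ and a dyadic $r\le\rho$, with $|F(z)|\ge r^{-2}$ and $|F|<4r^{-2}$ on $\mfC(z,4\ell^3r)\subset\mfC(z_0,8\ell^3\rho)$. Since $|F|\le2r_0^{-2}$, we have $r\ge r_0$.

Rescale by $r$. If \eqref{eq:dissipation} fails, then $\iint|v|^2\le\ell^{-60}$ on $\mfC(z,4\ell^3)$. By Lemma \ref{lem:Bernstein}, all derivatives of $F$ are bounded in the interior. So $|v|$ is Lipschitz in space and, up to negligible jumps, in time. Hence $|v|\lesssim\ell^{-10}$ on $\mfC(z,2\ell^3)$, and $|\nabla_Bv|\lesssim\ell^{-8}$ there by interpolation. As $\partial_tF=d_Bv$, the value of $|F|$ at $x$ changes by $O(\ell^{-2})$ over a time $\ell^6$. So $B$ hovers near $x$ during this time, contrary to (NH). This proves \eqref{eq:dissipation}.

Now fix $x_1$ and let $\chi^2=\exp(-|x-x_1|/R-(t_1-t)/R^2)$. Let $\mathcal E$ and $\mathcal J$ be the integrals of $\chi^2|F|^2$ and $\chi^2|v|^2$ over $[t_1-R^3,t_1]$ and all of space. The initial time and the jumps contribute less than $R^{-1}$, so \eqref{eq:energy} gives
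\begin{equation}\label{eq:EJ}
\int\chi^2|F_{B_{t_1}}|^2+\mathcal J\lesssim R^{-2}\mathcal E+R^{-1}.
\end{equation}
For $\rho\le R^{7/8}$, the weight $\chi$ is comparable to a constant on the cylinders in \eqref{eq:dissipation}. Integrating \eqref{eq:dissipation} over $z_0$ shows that the set $\{|F|\ge\rho^{-2},\ t\ge t_1-R^3/2\}$ has $\chi^2$-measure at most $C\ell^{75}\rho^6\mathcal J$. Earlier times contribute $o(1)$ to $\mathcal E$. Summing over dyadic $\rho\le R^{7/8}$,
\[
\mathcal E\lesssim\ell^{75}R^{7/4}\mathcal J+R^{-7/2}R^5 .
\]
Since $\ell^{75}R^{-1/4}\to0$, this and \eqref{eq:EJ} give $\mathcal E\lesssim R^{3/2}$. Hence $\int\chi^2|F_{B_{t_1}}|^2\lesssim R^{-1/2}$. As $|F|$ is Lipschitz, $|F_{B_{t_1}}(x_1)|^5\lesssim R^{-1/2}$.
\end{proof}

\begin{proposition}\label{prop:descent}
W.o.p., any scheme stays alive for $\lambda^{-3}$ steps, and $x_n$ is $2\lambda$-admissible for $R_2^3+2\le n\le\lambda^{-3}$.
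\end{proposition}

\begin{proof}
W.o.p.\ the scheme never stops in (ii), and (NH) holds. Initially $\|F\|_\infty\le R_1^{-4}$. By \eqref{eq:energy}, the curvature stays $o(1)$ up to time $2R_1^3$. After that it is $o(1)$ by Lemma \ref{lem:decay} with $R=R_1$. The curvature of $\tilde a_{n+1}$ differs from that of $\bar X_n(1)$ by $O(\lambda^{2/5})$, so the scheme never stops in (i).

For $n\ge R_2^3+2$, Lemma \ref{lem:decay} with $R=R_2$ gives $\|F_{a_n}\|_\infty\lesssim R_1^{-5}$. Together with the bounds imposed in (i) and (ii), this leaves room to replace $\lambda$ by $2\lambda$.
\end{proof}

\section{Localisation}

We return to the original units.

\subsection{Tori of polynomial size}

\begin{proposition}\label{prop:down}
Let $\lambda$ be a small power of $2$, let $L\le\lambda^{-N}$, and let $z$ be any orbit on $\T_L$. There are random fields $y,u$ and an event $\Omega$ of overwhelming probability, uniformly in $z$, with the following properties. The field $y$ has the law of $\Psi_{\lambda^2}$. On $\Omega$ we have $\|u\|_{C^{-1/4}}\lesssim\lambda^{-1}$ and $\Theta(y+u)\le\lambda^{-2}$. Finally, for $f\ge0$,
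\[
\bP^L_\lambda f(z)\ge\E\big[f([y+u]);\,\Omega\big].
\]
\end{proposition}

\begin{proof}
Any $x\in z$ is $\mu$-admissible for all small $\mu$, with $a=e=0$. Choose such a dyadic $\mu\le\lambda$, and run schemes at the levels $\mu,2\mu,\dots,\lambda$ in turn. Use polylogarithmically many steps at each level, as in Proposition \ref{prop:descent}. Adjust their number by at most four, so that the elapsed time is a multiple of the next step length. The total time is $\preceq\lambda^2$, and the failure probabilities sum to $O(\lambda^p)$.

At the last level, continue until the time is exactly $\lambda$. Let $y=y_n$ and $u=a_n+e_n$, and on failure complete $y$ with an independent copy. Conclude by \eqref{eq:scheme} and \eqref{eq:Theta}.
\end{proof}

In particular $\bP^L_\lambda1\ge1-C\lambda^2$, so $\bP^L_11\ge1-C\lambda$. Letting $\lambda\downarrow0$ shows that the process does not explode.

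\subsection{Comparing two tori}

\begin{proposition}\label{prop:compare}
Let $\lambda$ be a small power of $2$ and $\lambda^{-25}\le L,L'\le\lambda^{-N}$. Identify $\T_L$ and $\T_{L'}$ isometrically on $\mfB(0,\lambda^{-24})$. Let $x,x'$ be $\lambda$-admissible and equal on this ball. Let $t\le1/\lambda$ be a multiple of $\lambda^2$, and let $f\colon\mfX\to[0,1]$ be $1$-Lipschitz for $d_\lambda$. Then, for every $p$,
\[
|\bP^L_tf([x])-\bP^{L'}_tf([x'])|\le C_{p,N}\lambda^p .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: coupling the schemes.} Take noises which agree on the ball and are independent outside it. Let $m=\lambda^{-10}$ and $\rho_n=\lambda^{-24}-3m^2n$.

On the first torus, choose $U_{n+1}$ by Lemma \ref{lem:gauge}(a), so that $|a_{n+1}|\le K_1/r_0$ in rescaled units. On the second torus, check whether $|U_{n+1}\cdot\tilde a'_{n+1}|\le(K_1+1)/r_0$ on $\mfB(0,\rho_{n+1}+1)$, again in rescaled units. If so, use Lemma \ref{lem:gauge}(b) to choose $U'_{n+1}$ equal to $U_{n+1}$ on $\mfB(0,\rho_{n+1})$. If not, use Lemma \ref{lem:gauge}(a). For $r_0\ge2K_2/c_0$ both rules are schemes. For the second one, the noise of the first torus outside the ball is the auxiliary randomness. By Proposition \ref{prop:descent}, w.o.p.\ both stay alive.

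We claim that w.o.p.\ $|x_n-x_n'|\le C^n2^{-m/2}$ on $\mfB(0,\rho_n)$ for all $n\le\lambda^{-3}$. Assume this for $n$. By Lemma \ref{lem:locality}, the two solutions at the end of the step satisfy the required bound on $\mfB(0,\rho_n-2m^2)$. In rescaled units they differ from $\tilde a_{n+1}$ and $\tilde a'_{n+1}$ by $O(\lambda^{2/5})$ in $C^\eta$. These two connections have bounded derivatives, so by interpolation they differ by $o(1)$ uniformly on a slightly smaller ball. Thus the check succeeds and $U'_{n+1}=U_{n+1}$ on $\mfB(0,\rho_{n+1})$. A common gauge transformation preserves the uniform norm of a difference, and the claim follows.

\emph{Step 2: comparing the flows.} Let $n=t/\lambda^2$. Let $B,B'$ be the Yang--Mills flows started at time $\lambda^2$ from $\Phi_{\lambda^2}x_n$ and $\Phi_{\lambda^2}x_n'$, and let $w=B'-B$. By Lemma \ref{lem:locality}, initially $|w|\le2^{-m/3}$ on $\mfB(0,m)$. By Proposition \ref{prop:step} and Lemma \ref{lem:crude}(a), both curvatures are $O(\lambda^{-8})$ up to time $1$. Lemmas \ref{lem:Bernstein} and \ref{lem:crude}(b) bound each $\nabla_B^jw$ on the ball by a power of $1/\lambda$.

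Take $\chi=(e^{-|x|}-e^{-m})_+$, so that $|\nabla\chi|\le\chi+e^{-m}$. Then \eqref{eq:midpoint} gives
\[
\frac d{ds}\int\chi^2|w|^2\le C\lambda^{-8}\int\chi^2|w|^2+\lambda^{-C}e^{-2m}.
\]
Since $m\gg\lambda^{-8}$, Gr\"onwall's lemma and interpolation yield $d_\lambda(B,B')\le e^{-1/\lambda}$. We conclude by \eqref{eq:scheme}, applied to $f$ and $1-f$.
\end{proof}

The next result is the localisation principle. It reduces any local question to a torus of controlled size. Let $\hat\lambda=\lambda^{\kappa/4}$. From now on we only consider small $\lambda$ for which $\hat\lambda$ is a power of $2$.

\begin{proposition}\label{prop:reduce}
Let $f\colon\mfX\to[0,1]$ be $1$-Lipschitz for $d_\lambda$. Then, for every $p$, every $L$, every orbit $z$ and every $t\ge3\hat\lambda$,
\[
\bP^L_tf(z)\le\sup_{L'\le\lambda^{-25}}\sup_{z'}\bP^{L'}_{\hat\lambda}f(z')+C_p\lambda^p .
\]
\end{proposition}

\begin{proof}
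The quantity $M(L,t)=\sup_z\bP^L_tf(z)$ is non-increasing in $t$. This settles the case $L\le\lambda^{-25}$.

Let $\mu=\lambda^{2^k}$ with $k\ge0$, and let $\mu^{-25}<L\le\mu^{-50}$. Apply Proposition \ref{prop:down} at level $\hat\mu$, with $N=200/\kappa$. After time $\hat\mu$, w.o.p.\ the orbit has a representative $x$ with $\Theta(x)\le\mu^{-\kappa/2}$. Let $\varphi$ be a cut-off equal to $1$ on $\mfB(0,\mu^{-24})$ and supported in its unit neighbourhood. Regard $x'=\varphi x$ as a state on the torus of side $\mu^{-25}$. By \eqref{eq:Theta}, both $x$ and $x'$ are $\mu$-admissible, with $a=e=0$. Since $d_\lambda\le d_\mu$, Proposition \ref{prop:compare} gives
\[
M(L,t+\hat\mu)\le M(\mu^{-25},t)+C_p\mu^p
\]
for all multiples $t\le1$ of $\mu^2$.

Now $\mu^{-25}=(\mu^{1/2})^{-50}$, so we may repeat this with $k-1$ in place of $k$, down to $k=0$. At stage $k$ we take $t=\hat\lambda+\sum_{i<k}\hat\lambda^{2^i}$. The total time is at most $3\hat\lambda$, and the total error is $O(\lambda^p)$.
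\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Non-explosion was shown after Proposition \ref{prop:down}. By translation invariance we may take $x=0$. Let $S$ be the supremum of $|F|$ over $[\lambda^2,1]\times\mfB(0,1)$.

On a torus of side at most $\lambda^{-25}$, Proposition \ref{prop:down} at level $\hat\lambda$ shows that w.o.p.\ the orbit at time $\hat\lambda$ has a $\lambda$-tame representative. Then $S\le C\lambda^{-8}$, by Proposition \ref{prop:step} and Lemma \ref{lem:crude}(a). Apply Proposition \ref{prop:reduce} to $f=1\wedge(S-C\lambda^{-8})_+$. For all $L$, $z$, $q$ and $t\ge3\hat\lambda$ we obtain
\[
\Prob_z\big(S(X_t)>C\lambda^{-8}+1\big)\le C_q\lambda^q .
\]
The permitted values of $\lambda$ form a geometric sequence. Summing over those with $\lambda^2\le s$ and $3\hat\lambda\le t$ gives the moment bound, with $N_0=32/\kappa$.
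\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
(a) Fix $L$ and a small $\lambda$. By Proposition \ref{prop:down} at level $\hat\lambda$, from any orbit the process reaches the orbit of a $\lambda$-tame state at time $\hat\lambda$ with probability at least $\frac12$. With Lemma \ref{lem:overlap}, this gives
\[
\bP^L_{\hat\lambda+2\lambda^2}(z,A)-\bP^L_{\hat\lambda+2\lambda^2}(z',A)\le1-c/4
\]
for all $z,z',A$. So this kernel is a strict contraction in total variation. Its unique fixed point $\mu_L$ is the unique invariant measure of the semigroup. By uniqueness, $\mu_L$ is translation invariant.

Integrating Theorem \ref{thm:bound} against $\mu_L$ bounds the curvature on every compact subset of $(0,1]\times\R^3$, uniformly in $L$. This is tightness. Translation invariance and the moment bounds pass to limit points.

(b) Given small $s$, choose $\lambda$ with $\lambda^2\le s\lesssim\lambda^2$. Let $f$ be a $[0,1]$-valued $1$-Lipschitz function of the values $s^{3/4}|F_s(\sqrt s\,x_i)|$ at finitely many fixed points $x_i$, where the values carry the maximum norm. For small $s$ it is $1$-Lipschitz for $d_\lambda$. By Proposition \ref{prop:reduce}, applied to $f$ and $1-f$, it suffices to find the limit of $\bP^{L'}_{\hat\lambda}f(z')$, uniformly in $L'\le\lambda^{-25}$ and $z'$.

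Let $x=y+u$ be given by Proposition \ref{prop:down} at level $\hat\lambda$. Apply Proposition \ref{prop:step} at level $\sqrt s$, with $a=e=0$ and with $x$ as the rough part. W.o.p.,
\[
s^{3/4}F_{\Phi_sx}=s^{3/4}dP_sy+O(s^{1/8}/\hat\lambda),
\]
and the error tends to zero. The field $s^{3/4}(dP_sy)(\sqrt s\,\cdot)$ is Gaussian. Its covariance is a Riemann sum which converges to that of $dP_1\mathfrak h$, uniformly in $L'$, because $\sqrt s/L'\to0$ and $s/\hat\lambda^2\to0$. So the convergence holds under $\mu_L$ uniformly in $L$, and therefore under $\mu$. The limit law has no atom at zero, which gives the last assertion.

(c) The trivial connection is admissible at every level. Let $f$ be bounded and Lipschitz for some $d_{\lambda_0}$. Apply Proposition \ref{prop:compare} to $\T_L$ and $\T_{2L}$, with $\lambda\asymp L^{-1/25}$. It gives
\[
|\bP^L_tf([0])-\bP^{2L}_tf([0])|\lesssim1/L
\]
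for large $L$, which is summable over powers of $2$. The laws are tight by Theorem \ref{thm:bound}, so they converge.

The renormalised equation is invariant under isometries. We may thus also apply Proposition \ref{prop:compare} to two copies of $\T_L$ identified through any fixed isometry of $\R^3$. This shows that the limit is invariant.
\end{proof}

\appendix

\section{Extension of gauges}

\begin{lemma}\label{lem:gauge}
There are constants $K_1\le K_2$ with the following properties. Let $A$ be a smooth connection with $|F_A|\le1$ on a cubic torus whose side is a multiple of $16$.
\begin{itemize}
\item[(a)] There is a smooth $U$ with $|U\cdot A|\le K_1$.
\item[(b)] Suppose that $U_0$ is smooth on a ball $\mfB(0,\rho)$, with $|U_0\cdot A|\le K_1+1$ there. Then there is a smooth $U$ on the torus with $U=U_0$ on $\mfB(0,\rho-10)$ and $|U\cdot A|\le K_2$.
\end{itemize}
The choices can be made measurably.
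\end{lemma}

\begin{proof}
Call a local gauge \emph{good} if the connection is bounded in it by a constant independent of $A$ and of the torus. The radial gauge on a cube of bounded size is good. Two good gauges differ by a map with bounded gradient.

Write $Y^\epsilon$ for the closed $\epsilon$-neighbourhood of $Y$ in the maximum norm. Let $Y$ be a union of unit lattice cubes, and suppose we have a good gauge on $Y^\epsilon$. We extend its restriction to $Y^{\epsilon/4}$ over $Q^{\epsilon/4}$, where $Q$ is one more cube.

Relative to the radial gauge on $Q^1$, the given gauge is a map $u$ with bounded gradient on the polyhedron $\Pi=Y^{\epsilon/2}\cap Q^1$. Only finitely many shapes $\Pi$ occur. Since $\pi_0(G)=\pi_1(G)=\pi_2(G)=0$, every continuous map $\Pi\to G$ extends to the three-dimensional cube $Q^1$. By Arzel\`a--Ascoli, there is therefore a finite list of smooth maps $u_i\colon Q^1\to G$ such that every possible $u$ is uniformly close on $\Pi$ to some $u_i$. Take the first such $i$. Let $\varphi$ be a cut-off equal to $1$ on $Y^{\epsilon/4}$ and supported in the interior of $Y^{\epsilon/2}$. Then
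\[
u_i\exp\big(\varphi\log(u_i^{-1}u)\big)
\]
is the required extension, and its gradient is bounded.

Cubes whose coordinates agree modulo $4$ can be added simultaneously. So $64$ rounds cover the torus, whatever its size. For (a), start from $Y=\emptyset$. For (b), start from the cubes contained in $\mfB(0,\rho-2)$. The construction involves only finitely many explicit choices, so it is measurable.
\end{proof}

\end{document}
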